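# A Gaussian Border Theorem for Auctions with Allocative Externalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** When networks share unlicensed spectrum, each of them cares about the whole outcome of an auction, and not only about whether it wins. To optimize such an auction, one must know which interim lotteries over outcomes can be offered to all bidders simultaneously. Border's theorem settles this question for a single item without externalities. With externalities, no comparably tractable exact answer exists unless the polynomial hierarchy collapses.

We give an asymptotically exact answer for every finite outcome space. Suppose that no bidder's type changes the probability of any outcome by more than a fraction $\delta$ of that probability. Then, up to a factor $1-O(1/\sqrt{\log(1/\delta)})$, feasibility depends only on the ex ante lottery and one covariance matrix, and it coincides with feasibility for a single Gaussian bidder. The factor is independent of the priors and of the numbers of bidders, types, and outcomes. We use this to determine the asymptotically optimal revenue and second-best welfare in symmetric environments with many small, multidimensional bidders. The theorem also sharpens the Bernoulli theorem of Bednorz and Latała: the constant on its Gaussian part can be taken arbitrarily close to the optimal value $1$.

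## I. Introduction

### A. Motivations

Yu, Iosifidis, Huang, and Tassiulas [1] proposed an auction through which an LTE provider negotiates with Wi-Fi access point owners (APOs) over unlicensed channels. The auction has *allocative externalities*, because an APO that does not win still cares where the LTE carrier ends up. They analyzed a second-price format with identically distributed scalar types. Other mechanisms, non-identical APOs, and the multidimensional types that arise when APOs share channels were left for further study.

These questions run into a general obstacle. Incentive constraints and expected payments depend only on the *reduced form*, which lists the lottery over outcomes that each type of each bidder expects. For a single item without externalities, a bidder's winning probability is all that matters, and Border's inequalities [2] describe the feasible reduced forms. With externalities, the whole lottery matters. Gopalan, Nisan, and Roughgarden [3] showed that deciding feasibility is then #P-hard, even with two outcomes and two types per bidder.

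In a dense network, however, each decision affects many APOs, and it is natural for each of them to have a small say. A central limit theorem handles this regime when the number of outcomes is fixed. That is not enough for spectrum sharing, where the number of channel plans grows exponentially with the number of cells. We therefore seek a characterization whose accuracy depends only on how small each bidder's say is.

### B. Contributions

We address two questions: (1) *Which reduced forms are feasible under arbitrary allocative externalities?* (2) *What can the best mechanism achieve?* Our results are the following.

- *A Border theorem for small bidders:* Any set of bidders of small influence can be exchanged for one Gaussian bidder with the same total covariance, and conversely (Theorem 1). The loss is multiplicative and vanishes with the influence, uniformly in every other parameter. The remaining bidders are unrestricted.
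- *Optimal multidimensional mechanisms:* Mechanism design with small influences reduces to single-bidder problems linked by one matrix constraint (Corollary 1). In symmetric environments with small virtual values, we obtain the asymptotic optimum over all mechanisms, including its leading constant (Theorem 2). The incentive constraints hold exactly.
- *The sharp Bernoulli theorem:* Every finite set in $\mathbb R^K$ splits into an $\ell_1$-bounded part and a part whose Gaussian width is at most $1+\varepsilon$ times the Rademacher width of the set (Theorem 3).

Our constants are large and the convergence is slow. The results describe a limit, and they are not numerical guarantees for a particular deployment.

### C. Related Work

Jehiel, Moldovanu, and Stacchetti [4] formulated the multidimensional auction with externalities and optimized revenue within a class of auctions with scalar bids. Jehiel and Moldovanu [5] showed that efficiency is generically unattainable with multidimensional interdependent values. Theorem 2 applies to both kinds of problem. For revenue, its single-bidder step is a quadratic-cost screening problem of the type studied by Rochet and Choné [6].

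Exact extensions of Border's theorem cover various supply constraints [7], [8]. Cai, Daskalakis, and Weinberg [9] gave general algorithmic versions with additive error. For public decisions, Lang and Mishra [10] treated symmetric voting over two alternatives. He, Sandomirskiy, and Tamuz [11] solved the case of two agents and two outcomes. For the general case, they gave a reformulation through sets of uniqueness and necessary information inequalities. Xi and Xie [12] used normal approximation for a binary public good. Lindeberg-type bounds for maxima [13], [14] allow many outcomes, but their errors grow with the number of outcomes.

The closest dimension-free results hold up to universal constant factors. They include the Bernoulli theorem [15], its prescribed-law form due to Liu and Zadik [16], and the convex-order comparisons in [17], [18]. To our knowledge, a dimension-free comparison of this kind with factor tending to $1$ is new, even for fair binary types.

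Our Lemma 3 adapts the method of [16], which builds on [19]. The use of Cauchy noise, of a robust estimation potential, and of leave-one-out estimates comes from [16]. We give a full proof because we need a version for asymmetric types. Replacing variables one at a time is Lindeberg's idea, and Lemma 4 is in the spirit of Gundy's martingale decomposition [20]. The main new step is Lemma 5, where each replacement pays for its own error through a decrease in mutual information.

## II. System Model

### A. Basic Settings

There is a set $\mathcal K=\{1,\dots,K\}$ of bidders and a set $\mathcal X=\{1,\dots,m\}$ of outcomes. An outcome may be the identity of a winner, a channel, or a complete channel plan. We write $e_x$ for the $x$-th unit vector of $\mathbb R^m$. Logarithms are natural, and $I(\cdot\,;\cdot)$ denotes mutual information.

**Types:** Bidder $k$ has a private type $t_k$ in a finite set $\mathcal T_k$, with probabilities $f_k(\tau)>0$. Types are independent across bidders. They need not be scalar or identically distributed. Section V-B treats continuous types.

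**Allocation Rules:** An allocation rule maps each type profile to a lottery over $\mathcal X$. We denote the resulting random outcome by $X$.

### B. Reduced Forms and Influence

A *reduced form* $\pi$ consists of a lottery $p$ and lotteries $\pi_k(\tau)=(\pi_k(x|\tau))_{x\in\mathcal X}$ with $\mathbb E\,\pi_k(t_k)=p$ for every $k$. We delete outcomes with $p(x)=0$.

**Definition 1.** *The reduced form $\pi$ is implementable if some allocation rule satisfies $\Pr(X=x\mid t_k=\tau)=\pi_k(x|\tau)$ for all $k,\tau,x$.*

The *influence* of bidder $k$ and the *covariance* of a set $\mathcal L\subseteq\mathcal K$ are
$$
\mathrm{Inf}_k=\max_{x,\tau}\left|\frac{\pi_k(x|\tau)}{p(x)}-1\right|,\qquad 
\Sigma_{\mathcal L}=\sum_{k\in\mathcal L}\mathrm{Cov}\big(\pi_k(t_k)\big).
$$
For $c\in[0,1]$, the *damped* reduced form $\pi^c$ is given by $\pi^c_k=p+c(\pi_k-p)$. Damping preserves Bayesian incentive compatibility if payments are also multiplied by $c$.

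### C. The Gaussian Bidder

**Definition 2.** *The reduced form $\pi$ is Gaussian implementable on $\mathcal L$ if there is a joint law of $X\sim p$, the types $(t_k)_{k\notin\mathcal L}$, and $G\sim N(0,I_m)$ such that*

*(a) $G$ and the types $t_k$, $k\notin\mathcal L$, are mutually independent;*

*(b) $\Pr(X=x\mid t_k=\tau)=\pi_k(x|\tau)$ for $k\notin\mathcal L$;*

*(c) $\mathbb E[e_XG^{\top}]=\Sigma_{\mathcal L}^{1/2}$.*

The bidders in $\mathcal L$ enter this definition only through $\Sigma_{\mathcal L}$. Let $\mathcal G(p)$ be the set of positive semidefinite $\Sigma$ such that $\mathbb E[e_XG^\top]=\Sigma^{1/2}$ for some coupling of $X\sim p$ with $G$. For $\mathcal L=\mathcal K$, Definition 2 says that $\Sigma_{\mathcal K}\in\mathcal G(p)$.

**Table I: Main Notations**

| Symbol | Meaning |
|---|---|
| $p$, $\pi_k$ | Ex ante lottery and bidder $k$'s interim lottery |
| $\pi^c$ | Reduced form damped by the factor $c$ |
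| $\mathrm{Inf}_k$, $\Sigma_{\mathcal L}$ | Influence and total covariance |
| $\mathcal G(p)$ | Covariances feasible for a Gaussian bidder |
| $P$ | Centering matrix $I_m-\mathbf 1\mathbf 1^\top/m$ |
| $\mu_m$ | Expected maximum of $m$ independent $N(0,1)$ variables |

## III. Feasible Reduced Forms

Section III-A describes the Gaussian feasible set, Section III-B states the main theorem, and Section III-C discusses its hypothesis. The lemmas and theorems are proved in the appendix.

### A. Feasibility for the Gaussian Bidder

**Lemma 1.** *(a) A positive semidefinite $\Sigma$ belongs to $\mathcal G(p)$ if and only if*
$$
\mathrm{tr}(A^\top\Sigma^{1/2})+b\cdot p\le \mathbb E\max_x\big((AG)_x+b_x\big)\quad\text{for all }A\in\mathbb R^{m\times m},\ b\in\mathbb R^m. \tag{1}
$$
*(b) If $\Sigma\in\mathcal G(p)$ and $0\preceq\Sigma'\preceq\Sigma$, then $\Sigma'\in\mathcal G(p)$.*

*(c) For uniform $p$, $m\ge2$, and $s\ge0$, we have $s^2P\in\mathcal G(p)$ if and only if $s\le\mu_m/(m-1)$.*

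The inequalities (1) take the place of Border's inequalities. They involve neither the number of bidders nor the type distributions.

### B. The Gaussian Border Theorem

**Theorem 1.** *There is a universal constant $C$ with the following property. Let $\delta\in(0,1)$ and*
$$
c(\delta)=\max\Big\{0,\;1-\frac{C}{\sqrt{\log(1/\delta)}}\Big\}.
$$
*Let $\pi$ be any reduced form, and let $\mathcal L$ be any set of bidders with $\mathrm{Inf}_k\le\delta$ for all $k\in\mathcal L$.*

*(a) If $\pi$ is implementable, then $\pi^{c(\delta)}$ is Gaussian implementable on $\mathcal L$.*

*(b) If $\pi$ is Gaussian implementable on $\mathcal L$, then $\pi^{c(\delta)}$ is implementable.*

Thus two populations of small bidders with the same ex ante lottery and the same total covariance face asymptotically the same feasibility constraint. Their sizes and type spaces may be entirely different. In part (b), the damped lotteries are implemented exactly, including on arbitrarily rare outcomes.

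The proof has three steps. First, a separating hyperplane reduces feasibility to a single linear objective. We describe that objective by a sequence of increasingly accurate noisy observations of the outcome. Second, we replace the bidders one at a time. Each replacement slightly weakens the bidder's dependence on the observations, and this releases mutual information. Third, we charge the truncation error of each replacement to the information it releases. The charges telescope, so the total error does not grow with $K$ or $m$.

### C. Role of the Influence Bound

For fixed $p$, only boundedly many bidders can have large influence when type probabilities are at least some $f_{\min}>0$. Indeed, if $\pi$ is implementable, independence gives $\sum_k\mathrm{KL}(f_k(\cdot|X=x)\,\|\,f_k)\le\log(1/p(x))$. By Pinsker's inequality, at most $\sum_x\log(1/p(x))/(2\delta^2f_{\min}^2)$ bidders have influence above $\delta$, whatever $K$ is.

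Small influence *on average* is not sufficient. Let each of $K$ bidders be active with probability $1/K$. Choose the winner uniformly among the active bidders, or among all bidders if none is active. Then $\mathbb E\|\pi_k(t_k)-p\|_1=O(1/K)$. An active bidder wins with probability at least $1/2$, so the diagonal entries of $\Sigma_{\mathcal K}$ are $\Omega(1/K)$. A matrix in $\mathcal G(p)$ has diagonal entries $\|\mathbb E[\mathbf 1_{X=k}G]\|_2^2\le 2K^{-2}\log K$. Hence part (a) would need a damping factor tending to zero.

## IV. The Auctioneer's Optimal Mechanism

### A. The Design Problem

Write $\pi_k=p+a_k$, where $a_k:\mathcal T_k\to\mathbb R^m$ has mean zero and coordinates summing to zero. For such functions, let $(a,a')=\mathbb E[a(t_k)\cdot a'(t_k)]$ and $\|a\|^2=(a,a)$.

Let $v_k(\tau)\in\mathbb R^m$ list type $\tau$'s values for the outcomes. With quasi-linear utilities, $a_k$ is Bayesian incentive compatible if some interim payments $z_k$ satisfy
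$$
v_k(\tau)\cdot\big(a_k(\tau)-a_k(\tau')\big)\ge z_k(\tau)-z_k(\tau')\quad\text{for all }\tau,\tau'. \tag{2}
$$
These $a_k$ form a polyhedral cone $\mathcal C_k$. We consider two objectives.

**Revenue:** As in [4], the auctioneer commits to a threat lottery for each bidder who stays away. We assume that the auctioneer values only money and that each bidder has an indifferent type $\tau_0$ with $v_k(\tau_0)=0$, such as an idle APO. Voluntary participation requires $z_k(\tau_0)\le0$. Conversely, this condition and (2) ensure participation under the threat $\pi_k(\tau_0)$. We let $R_k(a_k)$ be the maximum of $\mathbb E z_k(t_k)$ subject to (2) and $z_k(\tau_0)\le0$.

**Welfare with Interdependent Values:** As in [5], bidder $j$'s value vector is a sum $\sum_kv_{jk}(t_k)$. The incentive condition is (2) with $v_k=v_{kk}$, because the other terms depend only on the report and can be absorbed into payments. Put $u_k=\sum_jv_{jk}$, and assume that all outcomes have the same ex ante welfare. The gain over a random outcome is $\sum_kR_k(a_k)$ with $R_k(a_k)=\mathbb E[u_k\cdot a_k]$.

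In both cases, $R_k$ is continuous, concave, and positively homogeneous on the closed convex cone $\mathcal C_k$. We use only these properties. The design problem is
$$
\mathrm{OPT}=\max\Big\{\sum_kR_k(a_k):\ a_k\in\mathcal C_k,\ (p+a_k)_{k}\text{ implementable}\Big\}, \tag{3}
$$
where $p$ is also a decision variable.

### B. Reduction to a Covariance Constraint

Let $\mathrm{OPT}_\delta$ be the supremum in (3) over reduced forms with all influences at most $\delta$. Define $\mathrm{COV}_\delta$ in the same way, with implementability replaced by $\sum_k\mathbb E[a_ka_k^\top]\in\mathcal G(p)$. Damping by $c$ preserves the cones and multiplies the objective by $c$. Theorem 1 therefore gives the following.

**Corollary 1.** *In every environment, $\mathrm{OPT}_\delta\ge c(\delta)\,\mathrm{COV}_\delta$ and $\mathrm{COV}_\delta\ge c(\delta)\,\mathrm{OPT}_\delta$.*

### C. The Optimal Value

We now return to (3), with no restriction on influence.

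**Lemma 2.** *The single-bidder problem $\max_{a\in\mathcal C_k}\{R_k(a)-\frac12\|a\|^2\}$ has a unique solution $\varphi_k$. It satisfies $R_k(\varphi_k)=\|\varphi_k\|^2$, and $R_k(a)\le(\varphi_k,a)$ for all $a\in\mathcal C_k$.*

We call $\varphi_k$ the *virtual value* of bidder $k$. Let $\Gamma=\sum_k\mathbb E[\varphi_k\varphi_k^\top]$, let $\gamma$ be its largest eigenvalue, and let $\bar\gamma=\mathrm{tr}\,\Gamma/(m-1)$.

**Theorem 2.** *Suppose that $m\ge2$ and $\gamma>0$, and put*
$$
\delta=\frac{2\mu_m}{\sqrt\gamma}\max_{k,\tau}\|\varphi_k(\tau)\|_\infty .
$$
*If $\delta$ is below a universal constant, then for a universal $C'$,*
$$
c(\delta)\,\frac{\mu_m\bar\gamma}{\sqrt\gamma}\le \mathrm{OPT}\le(1+C'\sqrt\delta)\,\mu_m\sqrt\gamma .
$$
*The lower bound is attained with uniform $p$ and $a_k=c(\delta)\,\mu_m\varphi_k/((m-1)\sqrt\gamma)$.*

Call the environment *symmetric* if every permutation of the outcomes, combined with some relabeling of bidders and types, leaves it unchanged. This includes heterogeneous bidders whose priors treat all outcomes alike. It also includes the symmetric single-object auction in which the object must be assigned. Uniqueness of $\varphi_k$ then makes $\Gamma$ invariant under permutations, so $\Gamma=\gamma P$ and $\bar\gamma=\gamma$. Consequently,
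$$
\mathrm{OPT}=(1+o(1))\,\mu_m\Big(\frac{1}{m-1}\sum_k\|\varphi_k\|^2\Big)^{1/2}\quad\text{as }\delta\to0, \tag{4}
$$
uniformly in $K$, $m$, and the type spaces.

For welfare, $\varphi_k$ is the orthogonal projection onto $\mathcal C_k$ of $\tilde u_k=P(u_k-\mathbb Eu_k)$. Dropping the incentive constraints gives the first best, with virtual values $\tilde u_k$. In symmetric environments where $\delta\to0$ for both problems, the second-best share of the first-best gain is therefore $(1+o(1))\big(\sum_k\|\varphi_k\|^2/\sum_k\|\tilde u_k\|^2\big)^{1/2}$.

## V. Example and Model Extension

### A. Example: LTE Channel Selection

An LTE provider must place its carrier on one of $m$ channels. Each of $K$ APOs uses a uniformly random channel $j$ and suffers an independent loss $r$ if the carrier is placed there. Both $j$ and $r$ are private, and the APOs can pay for protection.

Let $r$ take values $0=r_0<\dots<r_d$ with probabilities $g_0,\dots,g_d>0$, where $d\ge1$. Define $\omega_d=r_d$ and
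$$
\omega_i=r_i-(r_{i+1}-r_i)\frac{g_{i+1}+\dots+g_d}{g_i}\qquad(i<d),
$$
and assume that $\omega_i$ is nondecreasing. Appendix E shows that $\varphi_k(i,j)=\omega_i^+(\mathbf 1/m-e_j)$, where $\omega^+=\max\{\omega,0\}$. For a fixed loss distribution and $K/(m\log m)\to\infty$, equation (4) gives the optimal revenue
$$
(1+o(1))\,\mu_m\sqrt{K\,\mathbb E[(\omega^+)^2]/m}.
$$

### B. Extension: Continuous Types

Theorem 1 holds for arbitrary type spaces. Group the types by the dyadic cube of side $2^{-n}$ that contains $\pi_k(t_k)$, and let $\pi^{(n)}$ be the averaged reduced form. Influences do not increase, $\pi^{(n)}\to\pi$ uniformly, and $\Sigma^{(n)}_{\mathcal L}\preceq\Sigma_{\mathcal L}$. Both hypotheses of Theorem 1 pass to $\pi^{(n)}$, the Gaussian one by the rotation argument in Appendix A. The resulting allocation rules are bounded functions on a fixed probability space. Any weak $L^2$ limit point satisfies the required linear identities for $\pi^{c(\delta)}$.

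### C. Extension: The Sharp Bernoulli Theorem

For finite $\mathcal A\subset\mathbb R^K$, let $b(\mathcal A)=\mathbb E\max_{x\in\mathcal A}x\cdot t$ with $t$ uniform on $\{-1,1\}^K$. Let $g(\mathcal A)$ be the same quantity for a standard Gaussian vector. Bednorz and Latała [15] proved Talagrand's conjecture that $\mathcal A\subseteq\mathcal A_1+\mathcal A_2$, where both $\max_{\mathcal A_1}\|\cdot\|_1$ and $g(\mathcal A_2)$ are at most a universal multiple of $b(\mathcal A)$. Fair binary types in Theorem 1 give the following strengthening, and its proof does not use [15].

**Theorem 3.** *There is a universal $C''$ such that, for every $\varepsilon\in(0,1)$ and every finite $\mathcal A\subset\mathbb R^K$, there are sets with $\mathcal A\subseteq\mathcal A_1+\mathcal A_2$ and*
$$
g(\mathcal A_2)\le(1+\varepsilon)\,b(\mathcal A),\qquad \max_{x\in\mathcal A_1}\|x\|_1\le e^{C''/\varepsilon^2}\,b(\mathcal A).
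$$
*The factor $1+\varepsilon$ cannot be replaced by a constant below $1$, whatever dimension-free constant is allowed in the second bound.*

## VI. Conclusion

For bidders of small influence, the feasibility constraints of an auction with arbitrary allocative externalities reduce asymptotically to one Gaussian covariance constraint. This gives optimal values in symmetric multidimensional environments and the sharp Gaussian constant in the Bernoulli theorem.

Several questions remain open. We do not know whether the error in Theorem 1 can be improved to a power of $\delta$. Our proof establishes existence and does not give an efficient construction of the allocation rule. Finally, bidders of large influence, such as those in the second-price auction of [1], are retained in Definition 2 but are not simplified by it.

## Appendix

### A. Sources and Proof of Lemma 1

For functions on $\mathcal T_k$, the symbols $\langle\cdot,\cdot\rangle$, $\|\cdot\|_2$, and $\|\cdot\|_1$ refer to $L^2(f_k)$ and $L^1(f_k)$. Let $H_k$ be the subspace of mean-zero functions. We use three kinds of *source*, each a centered random element of $H_k$ with identity covariance.

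- The *type source* is $Z_k(\tau)=\mathbf 1_{t_k=\tau}/f_k(\tau)-1$. It determines $t_k$, and $\langle h,Z_k\rangle=h(t_k)-\mathbb Eh(t_k)$.
- The *$N$-fold source* is $N^{-1/2}$ times the sum of $N$ independent type sources.
- The *Gaussian source* is a standard Gaussian vector in $H_k$.

Fix $p$ and one source for each bidder. An array $y=(y_k(x))$ with $y_k(x)\in H_k$ is *attainable* if $X\sim p$ can be coupled with mutually independent sources so that $\mathbb E[Z_k\mid X]=y_k(X)$ for all $k$. The attainable arrays form a compact convex set containing $0$. This follows because couplings with fixed marginals form a weakly compact convex set, on which the sources are uniformly integrable.

To a reduced form $\pi$, associate $y_k(x)(\tau)=\pi_k(x|\tau)/p(x)-1$. Then $\pi^c$ corresponds to $cy$. By Bayes' rule, $\pi$ is implementable exactly when $y$ is attainable with type sources.

**Rotation.** Suppose that $G$ is a standard Gaussian vector of any dimension, $\mathbb E[e_XG^\top]=M$, and $M'M'^\top\preceq MM^\top$. Then $M'=MQ$ for a matrix $Q$ of operator norm at most $1$. With a fresh standard Gaussian $G''$, the vector $G'=Q^\top G+(I-Q^\top Q)^{1/2}G''$ is standard Gaussian and satisfies $\mathbb E[e_XG'^\top]=M'$.

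Let $B$ be the matrix whose row $x$ is $p(x)(y_k(x))_{k\in\mathcal L}$ in orthonormal coordinates. Then $BB^\top=\Sigma_{\mathcal L}$. Rotating in both directions shows that $\pi$ is Gaussian implementable on $\mathcal L$ exactly when $y$ is attainable with Gaussian sources on $\mathcal L$ and type sources elsewhere.

**Proof of Lemma 1.** The pairs $(\mathbb E[e_XG^\top],\mathbb Ee_X)$, over all $X$ coupled with $G$, form a compact convex set. Its support function is the right side of (1), which proves (a). Rotation proves (b).

For (c), take $X=\arg\max_xG_x$. The matrix $\mathbb E[e_XG^\top]$ commutes with permutations, has zero column sums, and has trace $\mu_m$. It therefore equals $\mu_mP/(m-1)$, and (b) gives sufficiency. Necessity is (1) with $A=I_m$ and $b=0$. ∎

### B. Preliminary Lemmas

A *score* is an array $T=(T_k(x))$ with $T_k(x)\in H_k$. We write $T_k(x,\tau)$ for its entries, and define
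$$
[T,y]=\sum_k\mathbb E\langle T_k(X),y_k(X)\rangle,\qquad w(T)=\max_{y\text{ attainable}}[T,y]\ge0 .
$$

**Lemma 3 (Multiscale description).** *Suppose that all sources are $N$-fold, and let $W>w(T)$. There exist $n\ge1$, scales $\lambda_\ell=2^\ell\lambda_0>0$, random variables $U_1,\dots,U_n$ coupled with $X$, and decompositions*
$$
T_k(X)=\sum_{\ell=1}^nD_{k\ell}+S_k
$$
*into bounded random functions on $\mathcal T_k$, such that $D_{k\ell}$ is determined by $U^\ell=(U_1,\dots,U_\ell)$ and*
$$
\sum_{\ell=1}^n\frac{I(X;U^\ell)}{\lambda_\ell}+\sum_{k,\ell}\lambda_\ell\,\mathbb E\|D_{k\ell}\|_2^2+\sum_k\mathbb E\|S_k\|_1\le C_0W,\qquad C_0=2^{17}. \tag{5}
$$

*Proof.* It suffices to treat $N=1$. For general $N$, regard the $N$ copies of bidder $k$ as separate bidders with scores $T_k/\sqrt N$. This leaves $w$ unchanged. Add their decompositions and multiply by $N^{-1/2}$. By the Cauchy–Schwarz and triangle inequalities, the left side of (5) does not increase.

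**Step 1: Estimation at one scale.** Write $w=w(T)$. By linear programming duality, there is $b\in\mathbb R^m$ with
$$
w=\mathbb E\max_x\Big(\sum_kT_k(x,t_k)+b_x\Big)-p\cdot b .
$$
Let $\rho$ be a convex function with $\rho'(u)=\min\{8,\max\{0,u+4\}\}$. Draw $s_k\sim f_k$ and standard Cauchy variables $\xi_k$, independently of each other and of $X$. The *observation at scale $\lambda$* is
$$
O_\lambda=\big(s_k,\ \lambda T_k(X,s_k)+\xi_k\big)_k .
$$
For any array $o=(\sigma_k,o_k)_k$, let $\hat x_\lambda(o)$ be the first minimizer of $\sum_k\rho(o_k-\lambda T_k(x,\sigma_k))-8\lambda b_x$.

Put $d_k(x)=T_k(X,s_k)-T_k(x,s_k)$ and
$$
h_\lambda(x)=\frac1\lambda\sum_k\big[\rho(\xi_k)-\rho(\xi_k+\lambda d_k(x))\big]+8(b_x-b_X),\qquad \Phi(\lambda)=\mathbb E\max_xh_\lambda(x).
$$
The maximum is attained at $\hat x=\hat x_\lambda(O_\lambda)$. Since $h_\lambda(X)=0$, we have $\Phi\ge0$. Convexity of $\rho$ and centering of $T$ give
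$$
\Phi(\lambda)\le\mathbb E\max_x\Big(\sum_k\rho'(\xi_k)T_k(x,s_k)+8b_x\Big)-8p\cdot b\le8w .
$$
For the last inequality, condition on $\xi$. The expected maximum is convex in each coefficient $\rho'(\xi_k)$, and by Jensen's inequality it is smallest when that coefficient is $0$. Raising every coefficient to $8$ therefore cannot decrease it.

Let $\Delta_k=\lambda d_k(\hat x)$. Evaluating $h_{\lambda/2}$ at $\hat x$ yields
$$
\Phi(\lambda/2)-\Phi(\lambda)\ge\frac1\lambda\sum_k\mathbb E\big[\rho(\xi_k)-2\rho(\xi_k+\Delta_k/2)+\rho(\xi_k+\Delta_k)\big].
$$
The bracket equals $\int_0^{|\Delta_k|}\rho''(\xi_k+u\,\mathrm{sgn}\,\Delta_k)\min\{u,|\Delta_k|-u\}\,du\ge0$. Because $\rho''=1$ on $(-4,4)$, it is at least $\min\{\Delta_k^2,4\}/8\ge\min\{\Delta_k^2,16\}/32$ when $|\xi_k|\le3$. Define
$$
\mathcal R(\lambda)=\sum_k\mathbb E\big[\min\{\Delta_k^2,16\}\mathbf 1_{|\xi_k|\le3}\big].
$$
Telescoping gives, for every $\lambda_0$ and $n$,
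$$
\sum_{\ell=1}^n\mathcal R(\lambda_\ell)/\lambda_\ell\le256\,w. \tag{6}
$$

**Step 2: Tracking the score across scales.** Take $\lambda_0$ small enough that $\lambda_0|T_k(x,\tau)|\le1$ everywhere. Let $U_\ell$ consist of an observation at scale $\lambda_\ell$ and a variable $\zeta_\ell$ uniform on $[-1,1]$. All the randomness is fresh at each level.

For each pair $(k,\tau)$, we define estimates $A_\ell=A_{k\ell}(\tau)$ of $T_k(X,\tau)$, starting from $A_0=0$. At level $\ell$, replace the $k$-th entry of the observation by $(\tau,\lambda_\ell A_{\ell-1}+\zeta_\ell)$, and apply $\hat x_{\lambda_\ell}$ to obtain an outcome $x'$. Let $A_\ell$ be the projection of $T_k(x',\tau)$ onto the interval with center $A_{\ell-1}$ and radius $1/\lambda_{\ell-1}$. Then $A_\ell$ is determined by $U^\ell$. Set
$$
r_\ell=\lambda_\ell\big(T_k(X,\tau)-A_\ell\big),\qquad D_{k\ell}(\tau)=A_\ell-A_{\ell-1},\qquad S_k(\tau)=r_n/\lambda_n .
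$$

Suppose that $|r_{\ell-1}|\le1$. The interval then contains $T_k(X,\tau)$, so
$$
r_\ell^2\le\min\{\lambda_\ell^2(T_k(X,\tau)-T_k(x',\tau))^2,\,16\}.
$$
The modified observation is a true observation with $s_k=\tau$ and noise $\xi_k=\zeta_\ell-2r_{\ell-1}$. Given $(X,U^{\ell-1})$, this noise is independent of the other entries and is uniform on a subinterval of $[-3,3]$. Its density $1/2$ is at most $16$ times the Cauchy density there. Hence
$$
\sum_{k,\tau}f_k(\tau)\,\mathbb E\big[r_\ell^2\mathbf 1_{|r_{\ell-1}|\le1}\big]\le16\,\mathcal R(\lambda_\ell).
$$
For each $(k,\tau)$, let $j\ge1$ be the first level with $|r_j|>1$, or $j=\infty$ if there is none. Put $Q=\sum_{\ell=0}^{\min\{j,n\}}r_\ell^2/\lambda_\ell$. By (6),
$$
\sum_{k,\tau}f_k(\tau)\,\mathbb EQ\le\lambda_0\sum_k\mathbb E\|T_k(X)\|_2^2+4096\,w. \tag{7}
$$

**Step 3: The three terms of (5).** We have $\lambda_\ell D_{k\ell}(\tau)=2r_{\ell-1}-r_\ell$, and this number has absolute value at most $2$. Thus $|r_\ell|+2\le2(|r_{\ell-1}|+2)$. If $j\le n$, then $|r_\ell|\le6\cdot2^{\ell-j}$ for $\ell\ge j$, and $1/\lambda_j\le Q$. Splitting each sum at $j$, with $1/\lambda_\infty=0$, we obtain
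$$
\sum_\ell\lambda_\ell D_{k\ell}(\tau)^2\le6Q+\frac4{\lambda_j}\le10Q,\qquad |S_k(\tau)|\le\frac1{\lambda_n}+6Q,
$$
$$
\sum_{\ell=0}^{n-1}\frac{\log(1+r_\ell^2)}{\lambda_\ell}\le Q+\frac1{\lambda_j}\sum_{i\ge0}2^{-i}\log(37\cdot4^i)\le11Q .
$$

For a standard Cauchy variable, the Poisson integral formula gives $\mathbb E\log(1+(\xi+a)^2)=\log(4+a^2)$. A shift by $a$ therefore has relative entropy $\log(1+a^2/4)$. Compare the law of $U_\ell$ given $X$ with the law obtained by putting $A_{k,\ell-1}$ in place of $T_k(X)$. The latter depends only on $U^{\ell-1}$, and the shifts are $2r_{\ell-1}$. Hence
$$
I(X;U_\ell\mid U^{\ell-1})\le\sum_{k,\tau}f_k(\tau)\,\mathbb E\log(1+r_{\ell-1}^2).
$$
The chain rule gives $\sum_\ell I(X;U^\ell)/\lambda_\ell\le\sum_\ell I(X;U_\ell\mid U^{\ell-1})/\lambda_{\ell-1}$.

Altogether, the left side of (5) is at most $27$ times the right side of (7), plus $K/\lambda_n$. Since $27\cdot4096<2^{17}$, it suffices to take $\lambda_0$ small and then $n$ large. ∎

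Define $\psi(u)=(1+|u|)\log(1+|u|)-|u|$. Then $\psi(0)=\psi'(0)=0$ and $\psi''(u)=1/(1+|u|)$.

**Lemma 4 (Truncation).** *Let $M_0=0,M_1,\dots,M_n$ be a real martingale, let $\theta>0$, and put $u_\ell=\mathbb E(|M_\ell|-\theta)^+$. There is a martingale $M'$ for the same filtration with $M'_0=0$, $|M'_\ell|\le\theta$, and*
$$
\mathbb E|M_\ell-M'_\ell|\le2\sum_{j\le\ell}u_j,\qquad \tfrac12\mathbb E(M'_\ell)^2\le(1+\theta)\,\mathbb E\psi(M_\ell)+2\theta\sum_{j\le\ell}u_j .
$$

*Proof.* Let $\hat M_\ell$ be the projection of $M_\ell$ onto $[-\theta,\theta]$, and let $a$ be its conditional mean at time $\ell-1$. If $M'_{\ell-1}>a$, set
$$
M'_\ell=\hat M_\ell+\frac{M'_{\ell-1}-a}{\theta-a}\,(\theta-\hat M_\ell).
$$
If $M'_{\ell-1}<a$, use the same formula with $-\theta$ in place of $\theta$. If $M'_{\ell-1}=a$, set $M'_\ell=\hat M_\ell$. This defines a martingale with values in $[-\theta,\theta]$.

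The sign of $M'_\ell-\hat M_\ell$ is fixed at time $\ell-1$. Therefore
$$
\mathbb E|M'_\ell-\hat M_\ell|=\mathbb E|M'_{\ell-1}-a|\le\mathbb E|M'_{\ell-1}-M_{\ell-1}|+u_\ell .
$$
Since $\mathbb E|M_\ell-\hat M_\ell|=u_\ell$, induction gives $\mathbb E|M'_\ell-\hat M_\ell|+u_\ell\le2\sum_{j\le\ell}u_j$. This proves the first bound. The second follows from $\frac12(M'_\ell)^2\le\frac12\hat M_\ell^2+\theta|M'_\ell-\hat M_\ell|$ and $\frac12\hat M_\ell^2\le(1+\theta)\psi(M_\ell)$. ∎

**Lemma 5 (Replacement).** *There are universal constants $\delta_*\in(0,1/4]$ and $C_1$ with the following property. Let $\delta\le\delta_*$, and let $N\le1/\delta$ be a positive integer. Suppose that $|y_k(x)(\tau)|\le\delta$ for all $k\in\mathcal L$, $x$, and $\tau$. Suppose also that $y$ is attainable with type or Gaussian sources on $\mathcal L$ and type sources elsewhere. Then $y/(1+C_1/\sqrt{\log(1/\delta)})$ is attainable with $N$-fold sources on $\mathcal L$ and type sources elsewhere.*

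*Proof.* Put $\eta=2/\sqrt{\log(1/\delta)}$ and $\kappa=2\delta^{1/4}$. Choose $\delta_*$ so that, for all $\delta\le\delta_*$,
$$
\eta,\kappa\le\tfrac12,\qquad\frac{1+\delta^{3/4}+24\eta^2}{1-\kappa}\le1+\eta,\qquad6\eta^2+2\delta^{3/4}\le\eta. \tag{8}
$$
Let $w$ refer to the *new* sources. By separation, it suffices to prove
$$
[T,y]\le\big(1+(2+25C_0)\eta\big)W \tag{9}
$$
for every score $T$ and every $W>w(T)$.

**Step 1: The information potential.** Let $T_{\mathcal L}$ be the restriction of $T$ to $\mathcal L$. Then $w(T_{\mathcal L})\le w(T)$, because the other sources may be drawn independently of everything else. Apply Lemma 3 to $T_{\mathcal L}$.

Take a coupling of $X$ with the old sources that attains $y$. Draw $U=U^n$ given $X$, conditionally independently of the sources. Then every old source satisfies
$$
\mathbb E[Z_k\mid X,U]=y_k(X). \tag{10}
$$
We replace the sources in $\mathcal L$ one at a time, keeping $X$, $U$, and all other sources fixed. The current sources $Z$ will remain mutually independent. Define
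$$
\mathcal I=\sum_{\ell=1}^nI(Z;U^\ell)/\lambda_\ell .
$$
Initially, $\mathcal I\le C_0W$ by data processing and (5).

**Step 2: Choosing a threshold for bidder $k$.** Let $Z_{-k}$ denote the current sources of the other bidders. Set
$$
M_\ell=\mathbb E[Z_k\mid Z_{-k},U^\ell],\qquad J_k=\sum_\ell\frac{I(Z_k;U^\ell\mid Z_{-k})}{\lambda_\ell},\qquad V_k=\sum_\ell\lambda_\ell\,\mathbb E\|D_{k\ell}\|_2^2,
$$
where $U^0$ is empty. Independence gives $M_0=0$. It also shows that $I(Z_k;U^\ell\mid Z_{-k})$ is the expected relative entropy of the law of $Z_k$ given $(Z_{-k},U^\ell)$ with respect to its prior.

For a type source, this relative entropy is $\sum_\tau f_k(\tau)[(1+M_\ell)\log(1+M_\ell)-M_\ell](\tau)$. For a Gaussian source, it is at least $\frac12\|M_\ell\|_2^2$. Comparing second derivatives shows that both expressions are at least $\|\psi(M_\ell)\|_1$. Hence
$$
\sum_\ell\mathbb E\|\psi(M_\ell)\|_1/\lambda_\ell\le J_k. \tag{11}
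$$
For $\theta>0$, define
$$
\alpha(\theta)=\theta\sum_\ell\frac{\mathbb E\|(|M_\ell|-\theta)^+\|_1}{\lambda_\ell},\qquad\beta(\theta)=\theta\sum_\ell\mathbb E\big\|D_{k\ell}\mathbf 1_{\lambda_\ell|D_{k\ell}|>\theta}\big\|_1 .
$$
Since $\min\{|u|,1\}\le2\log(1+|u|)$, we have $\int_0^1(|u|-\theta)^+d\theta\le2\psi(u)$. It follows that
$$
\int_0^1\alpha(\theta)\frac{d\theta}\theta\le2J_k,\qquad\int_0^\infty\beta(\theta)\frac{d\theta}\theta=V_k .
$$
The interval $[\delta,\delta^{3/4}]$ has mass $\eta^{-2}$ under $d\theta/\theta$. By Markov's inequality, it contains a point $\theta$ with
$$
\alpha:=\alpha(\theta)\le6\eta^2J_k,\qquad\beta:=\beta(\theta)\le3\eta^2V_k. \tag{12}
$$

**Step 3: Drawing the new source.** Apply Lemma 4 to each martingale $M_\ell(\tau)$, $\tau\in\mathcal T_k$. Using $\sum_{\ell\ge j}1/\lambda_\ell\le2/\lambda_j$ and (11), we obtain a function-valued martingale $M'$ with $M'_0=0$, $|M'_\ell|\le\theta$, and
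$$
\theta\sum_\ell\frac{\mathbb E\|M_\ell-M'_\ell\|_1}{\lambda_\ell}\le4\alpha,\qquad\sum_\ell\frac{\mathbb E\|M'_\ell\|_2^2}{2\lambda_\ell}\le(1+\theta)J_k+4\alpha. \tag{13}
$$
Given all variables constructed so far, draw $Z'_k$ with density
$$
z\longmapsto1+(1-\eta)\langle M'_n,z\rangle
$$
with respect to the law of the $N$-fold source. This is a probability density, because that source is centered and $|\langle M'_n,z\rangle|\le2\theta\sqrt N\le\kappa$ on its support.

By the martingale property, the density of $Z'_k$ given $(Z_{-k},U^\ell)$ is $1+(1-\eta)\langle M'_\ell,z\rangle$. At $\ell=0$ this equals $1$. Thus $Z'_k$ has the correct law and is independent of $Z_{-k}$.

For $|u|\le\kappa$, we have $(1+u)\log(1+u)-u\le u^2/(2(1-\kappa))$. Since the source has identity covariance on $H_k$, relations (13), (12), and (8) give
$$
\sum_\ell\frac{I(Z'_k;U^\ell\mid Z_{-k})}{\lambda_\ell}\le\frac{(1-\eta)^2}{1-\kappa}(1+\theta+24\eta^2)J_k\le(1-\eta)J_k .
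$$
Now $I(Z;U^\ell)=I(Z_{-k};U^\ell)+I(Z_k;U^\ell\mid Z_{-k})$, and the replacement leaves the first term unchanged. It therefore lowers $\mathcal I$ by at least $\eta J_k$. Since $\mathcal I\ge0$ throughout,
$$
\sum_{k\in\mathcal L}J_k\le C_0W/\eta, \tag{14}
$$
where each $J_k$ is evaluated at the time bidder $k$ is replaced.

**Step 4: The loss in score.** Let $\nu_k=\mathbb E\langle T_k(X),Z_k\rangle$ and $\nu'_k=\mathbb E\langle T_k(X),Z'_k\rangle$. Because $T_k(X)\in H_k$, we have $\nu'_k=(1-\eta)\mathbb E\langle T_k(X),M'_n\rangle$. Hence
$$
\nu_k-\frac{\nu'_k}{1-\eta}=\mathbb E\langle T_k(X),Z_k-M'_n\rangle .
$$
Write $T_k(X)=\sum_\ell D^-_\ell+F$, where $D^-_\ell=D_{k\ell}\mathbf 1_{\lambda_\ell|D_{k\ell}|\le\theta}$. Then $\mathbb E\|F\|_1\le\beta/\theta+\mathbb E\|S_k\|_1$.

The function $D^-_\ell$ is determined by $U^\ell$ and is bounded by $\theta/\lambda_\ell$. By (13),
$$
\sum_\ell\mathbb E\langle D^-_\ell,Z_k-M'_n\rangle=\sum_\ell\mathbb E\langle D^-_\ell,M_\ell-M'_\ell\rangle\le4\alpha .
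$$
The function $F$ is determined by $(X,U)$. By (10) and $\delta\le\theta$,
$$
\mathbb E\langle F,Z_k-M'_n\rangle=\mathbb E\langle F,y_k(X)-M'_n\rangle\le2\theta\,\mathbb E\|F\|_1\le2\beta+2\delta^{3/4}\mathbb E\|S_k\|_1 .
$$
Summing over $k$ and using (12), (14), (5), and (8), we get
$$
\sum_{k\in\mathcal L}\Big(\nu_k-\frac{\nu'_k}{1-\eta}\Big)\le\sum_{k\in\mathcal L}\big(24\eta^2J_k+6\eta^2V_k+2\delta^{3/4}\mathbb E\|S_k\|_1\big)\le25C_0\eta W .
$$

The final coupling attains an array $y'$ with the new sources, and $y'_k=y_k$ for $k\notin\mathcal L$. We have $[T,y']\le W$ and $\sum_{k\in\mathcal L}\nu'_k\le w(T_{\mathcal L})\le W$. Therefore
$$
[T,y]\le[T,y']+\frac\eta{1-\eta}\sum_{k\in\mathcal L}\nu'_k+25C_0\eta W,
$$
which implies (9). ∎

### C. Proof of Theorem 1

Take $C=\max\{10C_1,\sqrt{\log(1/\delta_*)}\}$. If $\delta>\delta_*$, then $c(\delta)=0$, and the array $0$ is always attainable. Assume from now on that $\delta\le\delta_*$.

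**Part I: Statement (b).** Apply Lemma 5 with Gaussian sources on $\mathcal L$ and $N=1$. The attainable set is convex and contains $0$, so it also contains $c(\delta)y$.

**Part II: Statement (a).** Let $\delta_j=\delta^{(5/4)^j}$ and $N_j=\lfloor1/\delta_j\rfloor\ge\delta_j^{-1/2}$. Apply Lemma 5 with $N=N_0$. Then draw the $N_0$ summands of each new source conditionally on their sum, and regard them as separate bidders with type sources. By exchangeability, the conditional mean of each summand given $X$ is $N_0^{-1/2}$ times that of the source. Its entries are thus at most $\delta_0/\sqrt{N_0}\le\delta_1$ in absolute value.

Apply Lemma 5 to these bidders with $(\delta_1,N_1)$, and continue. After any number of rounds, the product of the damping factors is at least
$$
1-\frac{C_1}{\sqrt{\log(1/\delta)}}\sum_{j\ge0}(4/5)^{j/2}\ge1-\frac{10C_1}{\sqrt{\log(1/\delta)}} .
$$
Recombining the copies of each original bidder shows that $c(\delta)y$ is attainable with $(N_0\cdots N_j)$-fold sources on $\mathcal L$, for every $j$.

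By the central limit theorem, these sources converge in law to Gaussian sources. The couplings are tight, so a subsequence converges weakly. The sources stay independent in the limit, and their bounded second moments allow $\mathbb E[\mathbf 1_{X=x}Z_k]$ to pass to the limit. Hence $c(\delta)y$ is attainable with Gaussian sources on $\mathcal L$. By Appendix A, this is statement (a). ∎

### D. Proofs of Lemma 2 and Theorem 2

**Part I: Lemma 2.** The objective is continuous and strictly concave, and it tends to $-\infty$ as $\|a\|\to\infty$. It therefore has a unique maximizer. Optimality along the ray through $\varphi_k$ gives $R_k(\varphi_k)=\|\varphi_k\|^2$.

For $a\in\mathcal C_k$ and $s>0$, concavity and homogeneity give $R_k(\varphi_k+sa)\ge R_k(\varphi_k)+sR_k(a)$. Optimality then implies $sR_k(a)\le s(\varphi_k,a)+s^2\|a\|^2/2$. Divide by $s$ and let $s\to0$.

**Part II: The lower bound.** Take $p$ uniform, $s=\mu_m/(m-1)$, and $a_k=s\varphi_k/\sqrt\gamma$. Since $m/(m-1)\le2$, every entry of $m\,a_k$ is at most $\delta<1$ in absolute value. Thus $(p+a_k)_k$ is a reduced form with all influences at most $\delta$.

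Because $\Gamma\mathbf 1=0$, its covariance satisfies $s^2\Gamma/\gamma\preceq s^2P$. By Lemma 1, this covariance lies in $\mathcal G(p)$. Theorem 1(b) implements $p+c(\delta)a_k$, and by Lemma 2 its value is $c(\delta)\,s\,\mathrm{tr}\,\Gamma/\sqrt\gamma=c(\delta)\mu_m\bar\gamma/\sqrt\gamma$.

**Part III: The upper bound.** For every feasible point of (3), Lemma 2 and $\mathbb E\varphi_k=0$ give
$$
\sum_kR_k(a_k)\le\sum_k(\varphi_k,a_k)=\mathbb E\sum_k\varphi_k(t_k)_X\le\mathbb E\max_x\sum_k\varphi_k(t_k)_x .
$$
Put $B=\max_{k,\tau}\|\varphi_k(\tau)\|_\infty$, $\kappa=\sqrt\delta$, $\lambda=\kappa/B$, and $F(z)=\lambda^{-1}\log\sum_xe^{\lambda z_x}$.

Fix $z\in\mathbb R^m$, and let $q$ be the probability vector proportional to $(e^{\lambda z_x})_x$. For a centered random vector $V$, set $h_x=\lambda(V_x-q\cdot V)$ and $Y=\sum_xq_x(e^{h_x}-1-h_x)\ge0$. Then
$$
\lambda\,\mathbb E[F(z+V)-F(z)]=\mathbb E\log(1+Y).
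$$

*Case A: $V=\varphi_k(t_k)$.* Here $|h_x|\le2\kappa$. With $\sigma^2=\sum_xq_x\mathbb Eh_x^2$, we get $\mathbb E\log(1+Y)\le\mathbb EY\le e^{2\kappa}\sigma^2/2$.

*Case B: $V=aG_k$,* where $1\le a\le2$ and $G_k$ is a centered Gaussian vector with the covariance of $\varphi_k(t_k)$. Each $h_x$ is Gaussian with variance at most $16\kappa^2$. With the same $\sigma^2$ as in Case A, we have $\mathbb EY\ge a^2\sigma^2/2$. Jensen's inequality and $e^h-1-h\le h^2e^{|h|}/2$ give $\mathbb EY^2\le C_2\kappa^2\sigma^2$ for a universal $C_2$. Since $\log(1+Y)\ge Y-Y^2/2$, we get $\mathbb E\log(1+Y)\ge(a^2-C_2\kappa^2)\sigma^2/2$.

Take $a^2=e^{2\kappa}+C_2\kappa^2$, which is at most $4$ for small $\delta$. Replacing the $\varphi_k(t_k)$ one at a time by independent vectors $aG_k$ then cannot decrease $\mathbb EF$. Also, $\Gamma\preceq\gamma I_m$ and Jensen's inequality give $\mathbb E\max_x(\sum_kG_k)_x\le\mu_m\sqrt\gamma$. Since $\max_xz_x\le F(z)\le\max_xz_x+\lambda^{-1}\log m$,
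$$
\mathrm{OPT}\le a\mu_m\sqrt\gamma+\frac{\log m}\lambda=\Big(a+\frac{\sqrt\delta\,\log m}{2\mu_m^2}\Big)\mu_m\sqrt\gamma .
$$
Finally, $a=1+O(\sqrt\delta)$, and $(\log m)/\mu_m^2$ is bounded for $m\ge2$. ∎

### E. Virtual Values in Section V-A

Merge the types with zero loss into $\tau_0$, and put $n_j=\mathbf 1/m-e_j$. Type $(i,j)$ values a vector $a$ with zero coordinate sum at $r_i\,n_j\cdot a$. Define $\varphi(i,j)=\omega_i^+n_j$. This function has mean zero, and it vanishes at $\tau_0$ because $\omega_0<0$.

For $a\in\mathcal C_k$, let $o_{ij}=n_j\cdot(a(i,j)-a(\tau_0))$ and $U_{ij}=r_io_{ij}-z_k(i,j)$. Condition (2) makes $o_{ij}$ nondecreasing in $i$, with $o_{0j}=0$. It also gives $U_{i+1,j}\ge U_{ij}+(r_{i+1}-r_i)o_{ij}$, and participation gives $U_{0j}\ge0$. Summation by parts yields
$$
\mathbb Ez_k\le\mathbb E[\omega_io_{ij}]\le\mathbb E[\omega_i^+o_{ij}]=(\varphi,a).
$$

For $a=\varphi$, choose the payments that make these inequalities for $U$ tight. They are nonnegative and give $\mathbb Ez_k=\|\varphi\|^2$. Monotonicity of $\omega^+$ ensures truthful reporting of the loss. Reporting a wrong channel is no better than reporting $\tau_0$, because $n_j\cdot n_{j'}<0$ for $j\ne j'$. Hence $\varphi\in\mathcal C_k$, and
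$$
R_k(a)-\tfrac12\|a\|^2\le(\varphi,a)-\tfrac12\|a\|^2\le\tfrac12\|\varphi\|^2,
$$
with equality at $a=\varphi$. Thus $\varphi_k=\varphi$ and $\Gamma=K\,\mathbb E[(\omega^+)^2]\,P/m$. ∎

### F. Proof of Theorem 3

**Part I: The decomposition.** Let $G\sim N(0,I_K)$ and $\delta\in(0,1)$. Over maps $s:\mathcal A\to\mathbb R^K$, define
$$
\Lambda=\min_s\Big\{\mathbb E\max_{x\in\mathcal A}(x-s(x))\cdot G+\delta\max_{x\in\mathcal A}\|s(x)\|_1\Big\}.
$$
The minimum is attained because the first term is nonnegative and the second is coercive.

Let $\mathcal M$ be the compact convex set of arrays $M_x=\mathbb E[\mathbf 1_{X=x}G]$, over all $\mathcal A$-valued $X$ coupled with $G$. The first term is $\max_{M\in\mathcal M}\sum_x(x-s(x))\cdot M_x$. The second is the maximum of $\sum_xs(x)\cdot z_x$ subject to $\sum_x\|z_x\|_\infty\le\delta$. The minimax theorem gives
$$
\Lambda=\max\Big\{\sum_xx\cdot M_x:\ M\in\mathcal M,\ \sum_x\|M_x\|_\infty\le\delta\Big\}.
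$$

Take a maximizer $M$ and a corresponding $X$. Choose a probability vector $p'$ with $p'(x)\ge\|M_x\|_\infty/\delta$. With probability $\sqrt\delta$, replace $X$ by an independent draw from $p'$. The new law $p$ satisfies $p\ge\sqrt\delta\,p'$. On its support, the vector
$$
Y(x)=\mathbb E[G\mid X=x]=(1-\sqrt\delta)M_x/p(x)
$$
therefore satisfies $\|Y(x)\|_\infty\le\sqrt\delta$.

For uniform types $t_k\in\{-1,1\}$, set $\pi_k(x|\tau)=p(x)(1+\tau Y_k(x))$. This reduced form is Gaussian implementable on $\mathcal K$, and its influences are at most $\sqrt\delta$. Theorem 1(b) gives a coupling with $\mathbb E[t\mid X]=c(\sqrt\delta)Y(X)$. Hence
$$
b(\mathcal A)\ge\mathbb E[X\cdot t]=c(\sqrt\delta)(1-\sqrt\delta)\,\Lambda .
$$
For $\delta=e^{-C_3/\varepsilon^2}$ with a large universal $C_3$, this gives $\Lambda\le(1+\varepsilon)b(\mathcal A)$. With a minimizing $s$, the sets $\mathcal A_1=\{s(x):x\in\mathcal A\}$ and $\mathcal A_2=\{x-s(x):x\in\mathcal A\}$ satisfy both bounds.

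**Part II: Optimality of the constant.** Let $\mathcal A=\{\pm K^{-1/2}\mathbf 1\}$, so that $b(\mathcal A)\to\sqrt{2/\pi}$ as $K\to\infty$. Suppose that $\mathcal A\subseteq\mathcal A_1+\mathcal A_2$, where $\mathcal A_1$ has $\ell_1$-radius at most a fixed $L$. Projecting onto $K^{-1/2}\mathbf 1$ shows that $\mathcal A_2$ contains two points at distance at least $2-2L/\sqrt K$. Hence $g(\mathcal A_2)\ge(1-L/\sqrt K)\sqrt{2/\pi}=(1-o(1))\,b(\mathcal A)$. ∎
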